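\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\cL}{\mathcal L}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\tr}{\operatorname{tr}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{rema}[theorem]{Remark}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Generic Compactness and Non-compactness]{Generic Compactness and Non-compactness for the Prescribed Scalar Curvature Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the metrics of prescribed positive scalar curvature in a positive conformal class on a closed $n$-manifold. When $n\leq 6$ we prove that there are finitely many such metrics for an open and dense set of curvature functions. When $n\geq 7$ we show that this fails in every positive conformal class, including that of the round sphere. There is then a $C^2$-open set of functions, accumulating at the constants, each of which is the scalar curvature of a sequence of conformal metrics with volumes tending to infinity.
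\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$, $n\geq3$, be a closed connected Riemannian manifold with positive Yamabe invariant. The prescribed scalar curvature problem \cite{KW}, known on the round sphere as the Nirenberg problem, asks for a metric conformal to $g$ whose scalar curvature is a given function. It amounts to solving
\begin{equation}\label{eq}
L_gu+Ku^{\frac{n+2}{n-2}}=0,\quad u>0\quad\text{on }M,
\end{equation}
where $L_g=\Delta_g-c(n)R_g$ and $c(n)=\frac{n-2}{4(n-1)}$. The metric $u^{\frac4{n-2}}g$ then has scalar curvature $c(n)^{-1}K$ and volume $\int_Mu^{\frac{2n}{n-2}}$. We take $K$ in the space $C^\infty_+(M)$ of smooth positive functions and write $\Phi_K$ for the set of solutions.

For constant $K$ this set is well understood. Apart from the round sphere it is compact when $n\leq24$, by Khuri, Marques and Schoen \cite{KMS}. For $n\geq25$ there are counterexamples due to Brendle \cite{Br} and Brendle and Marques \cite{BM}, and Gong and Li \cite{GL} showed that even the volume can be unbounded. These examples are exceptional: compactness holds if the Weyl tensor has no zeros \cite{LZh,Ma}, and hence for generic metrics.

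For variable $K$ the corresponding question is whether $\Phi_K$ is compact for a generic function $K$. Such a statement is what allows a count of all solutions by degree or Morse theory. It was proved on $S^3$ by Chang, Gursky and Yang \cite{CGY} and Schoen and Zhang \cite{SZ} (see also \cite{Li1}), on all other three-manifolds by Li and Zhu \cite{LZ}, on $S^4$ by Li \cite{Li2}, and on $S^5$ by Chen and Lin \cite{CL3}. In high dimensions the known estimates require $K$ to be flat at critical points \cite{Li1,CL1,CL3}, which is not generic, or concern solutions with bounded energy and zero weak limit (see \cite{MM}).

In the other direction, Chen and Lin \cite{CL1,CL2} discovered that energy bounds can be lost when the order of flatness is below $\frac{n-2}{2}$, and they constructed rotationally symmetric solutions on $S^n$ with unbounded energy. Wei and Yan \cite{WY} obtained infinitely many solutions for rotationally symmetric $K$ with a hypersurface of maxima (see also \cite{JP}). These examples depend on symmetry. To our knowledge the generic question was not settled for any manifold of dimension $n\geq7$. We answer it for all manifolds and all dimensions. A solution is called \emph{nondegenerate} if the linearization of \eqref{eq} there has trivial kernel.

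\begin{theorem}[Compactness]\label{main1}
Let $3\leq n\leq6$. There is a subset of $C^\infty_+(M)$, open in the $C^3$ topology and dense in the $C^\infty$ topology, such that for each $K$ in it the set $\Phi_K$ is finite and consists of nondegenerate solutions.
\end{theorem}

For $n=3$ this follows from the works just quoted. For $n=4,5,6$, explicit conditions for compactness are given in theorem \ref{apriori}.

\begin{theorem}[Non-compactness]\label{main2}
Let $n\geq7$. There is a nonempty set $\mathcal N\subset C^\infty_+(M)$, open in the $C^2$ topology, such that:

(a) for each $K\in\mathcal N$ there are $u_k\in\Phi_K$ with $\int_Mu_k^{\frac{2n}{n-2}}\to\infty$,

(b) every positive constant is a $C^\infty$ limit of elements of $\mathcal N$,

(c) every $K\in C^\infty_+(M)$ with $\Phi_K\neq\emptyset$ is a $C^{1,\alpha}$ limit of elements of $\mathcal N$, for all $\alpha<1$.
\end{theorem}

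Thus generic compactness holds if and only if $n\leq6$, whatever the conformal class. Theorem \ref{main2} is deduced from a more precise statement, in which $W_g$ denotes the Weyl tensor.

\begin{theorem}[Towers of every height]\label{towers}
Let $n\geq7$ and let $u_0\in\Phi_{K_0}$ be nondegenerate, where $K_0\in C^\infty_+(M)$ is constant near a point $q_0$. Assume that either $W_g(q_0)\neq0$ or $W_g\equiv0$ near $q_0$. Let $H\in C^\infty(M)$ have a nondegenerate critical point at $q_0$ with $\Delta_gH(q_0)<0$. Then there are $\delta,t_0,c>0$ such that, if $0<t<t_0$ and $K$ is smooth with
\[
\|K-K_0-tH\|_{C^2(M)}<\delta t,
\]
then for every $k\geq1$ there is $u_k\in\Phi_K$ with $\int_Mu_k^{\frac{2n}{n-2}}\geq ck$.
\end{theorem}

The solution $u_k$ consists of $u_0$ and $k$ nested bubbles. The essential point is that $t_0$ does not depend on $k$.

\begin{rema}
Suppose that the Yamabe equation has a nondegenerate solution. A generic $H$ has a nondegenerate maximum at a point satisfying the hypothesis on $W_g$. For such $H$ the set $\Phi_{1+tH}$ is therefore infinite for all small $t>0$, even when $\Phi_1$ is finite.
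\end{rema}

Our approach follows the scheme that Disconzi and Khuri \cite{DK}, after \cite{KMS}, applied to manifolds with umbilic boundary. One compares a solution with a bubble in conformal normal coordinates. Radial symmetry then removes the metric from the leading terms of the Pohozaev identity, and what remains restricts the regular part of the solution. In \cite{DK} the peaks are also forced onto the boundary; here they are forced towards the critical set of $K$. We use this scheme but none of the theorems of \cite{DK}. The sharp dimension ranges for the boundary problem have since been found to be smaller \cite{GKMW}.

In our setting the identity says that a bubble of scale $\ve$ on a background of height $e$ satisfies $e\,\ve^{\frac{n-2}2}\approx-\ve^2\Delta K$. If $n\leq6$ the background is therefore bounded, which leads to theorem \ref{main1}. If $n\geq7$ it is large, and may itself be a bubble. Towers of a fixed number of bubbles have been constructed many times, for instance in \cite{DDM,LL,MPV}, with a perturbation parameter that is small depending on that number. We remove this dependence by measuring the correction term with a single power weight, chosen so that the error in the equation for each bubble is small compared with the leading term of that same bubble.

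Several other ideas are borrowed. Weighted sup norms were used for large numbers of bubbles of comparable size in \cite{WY,GL}. The radius $\rho$ of section \ref{conv} is a variant of Druet's radius of influence, and a six-dimensional resonance like ours occurs in his work on linear perturbations \cite{Dr}. The four-dimensional matrix of section \ref{comp} is that of \cite{BCCH,Li2}.

We expect, but do not prove, that growth of the volume is the only generic source of non-compactness.

\begin{conjecture}
For $n\geq7$ and generic $K$, only finitely many elements of $\Phi_K$ have volume below any given bound.
\end{conjecture}

\section{Setting, notation, and basic definitions}

Put $m=\frac{n-2}2$, $p=\frac{n+2}{n-2}$ and $\kappa=n(n-2)$, so that $mp=m+2$ and $m(p+1)=n$. The bubble $U(y)=(1+|y|^2)^{-m}$ solves $\Delta U+\kappa U^p=0$, and all positive entire solutions are translates of $U_\ve=\ve^{-m}U(\cdot/\ve)$ \cite{CGS}. The solutions of $\Delta Z+p\kappa U^{p-1}Z=0$ on $\RR^n$ that vanish at infinity are spanned by
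\[
Z_0=-mU-y\cdot\nabla U,\qquad Z_a=-\partial_aU,\quad1\leq a\leq n;
\]
see \cite{CL1}. We will meet the constants
\begin{gather*}
\beta_0=\frac1{p+1}\int U^{p+1},\qquad\beta_1=\frac1{n(p+1)}\int|y|^2U^{p+1},\\
\beta_2=m\kappa\int U^p=2m^2|S^{n-1}|.
\end{gather*}

We use conformal normal coordinates \cite{LP}. For $\xi\in M$ there is a metric $g_\xi=\Lambda_\xi^{2/m}g$, with $\Lambda_\xi(\xi)=1$ and $d\Lambda_\xi(\xi)=0$, whose normal coordinates on a ball $B_{r_0}$ satisfy
\begin{equation}\label{cnc}
J:=\sqrt{\det g_\xi}=1+O(|x|^6),\quad R=O(|x|^2),\quad\Delta R(0)=-\tfrac16|W_g(\xi)|^2.
\end{equation}
The construction depends smoothly on $\xi$ and on an orthonormal frame, so all bounds are uniform. Recall that $L_g(\Lambda_\xi f)=\Lambda_\xi^pL_{g_\xi}f$ and $dV_{g_\xi}=\Lambda_\xi^{p+1}dV_g$.

The Green's function $G$ of $-L_g$ is comparable to $\dist^{-2m}$, and is asymptotic to $\gamma\dist^{-2m}$ at the diagonal, where $\gamma^{-1}=\kappa\int U^p$. Solutions of \eqref{eq} satisfy
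\begin{equation}\label{green}
u(x)=\int_MG(x,z)K(z)u(z)^p\,dV(z).
\end{equation}

\begin{defi}
A positive function $K\in C^3(M)$ is \emph{admissible} if it is a Morse function and $\Delta_gK\neq0$ on its critical set $\Crit K$.
\end{defi}

\textbf{Conventions for sections \ref{conv}--\ref{set}:}

(i) $4\leq n\leq6$, $K_i\to K$ in $C^3(M)$ with $K$ admissible, and $u_i\in\Phi_{K_i}$.

(ii) We pass to subsequences freely and often omit the index $i$. Constants $c,C>0$ may depend on the sequence but not on $i$, and $A\approx B$ means $cB\leq A\leq CB$.

(iii) In normal coordinates $r=|x|$, and $\nabla^T$ is the part of the gradient tangent to the spheres $\partial B_r$.

\section{Basic convergence results}\label{conv}

\begin{defi}
A \emph{peak} of radius $\bar r_i\in(0,r_0/4]$ is a sequence of local maxima $x_i$ of $u_i$ such that $\bar r_i^{\,m}u_i(x_i)\to\infty$ and $u_i\leq Cu_i(x_i)$ on $B_{4\bar r_i}(x_i)$.
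\end{defi}

When studying a peak we use the metric $g_{x_i}$ and its normal coordinates, and we multiply $u_i$ and $K_i$ by constants so that $K_i(x_i)=\kappa$. Define $\ve$ by $u(x_i)=\ve^{-m}$. Elliptic estimates and \cite{CGS} give $\ve^mu(\ve y)\to U$ in $C^2_{loc}$. Let $\rho$ be the largest number in $(0,\bar r]$ such that
\begin{equation}\label{rho}
u\leq3U_\ve\quad\text{on }B_\rho.
\end{equation}
Then $\rho/\ve\to\infty$, and $|\nabla u|\leq CU_\ve/(\ve+r)$ on $B_{3\rho/4}$. Set
\[
\ell=\ve^m\rho^{-2m},\qquad I=(\ve/\rho)^{2m},\qquad e=\int_{M\setminus B_\rho}G(x_i,z)K_iu^p\,dV.
\]
The function $v_i(y)=\ell^{-1}u(\rho y)$ is at most $3|y|^{-2m}$ on $B_1$ and solves $Lv_i+(\ve/\rho)^2K_iv_i^p=0$ in the rescaled metric. Hence $v_i\to v$ in $C^2_{loc}(B_1\setminus\{0\})$. We write $v=|y|^{-2m}+h$.

\begin{lemma}\label{limit}
(a) If $n=4$, then $h$ extends to a $C^1$ function on $B_1$.

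(b) If $\rho\to0$, then $h$ is harmonic and nonnegative on $B_1$, and $e/\ell\to h(0)$.

(c) If $\rho\to0$ and $\rho<\bar r$, then $h(0)>0$.
\end{lemma}

\begin{proof}
By \eqref{rho} and dominated convergence, $(\ve/\rho)^2K_iv_i^p$ converges on $B_1$ to $\gamma^{-1}$ times the Dirac mass, and it tends to zero uniformly away from the origin. If $n=4$, then \eqref{cnc} shows that $L|y|^{-2}$ is bounded off the origin in the limit metric. So $Lh$ is a bounded function, which gives (a).

Suppose $\rho\to0$ and split \eqref{green} into integrals over $B_\rho$ and its complement. After rescaling, the first tends to $|y|^{-2m}$. The second is a nonnegative solution of the homogeneous equation on $B_1$ with value $e/\ell$ at the origin. By the Harnack inequality it converges on compact subsets of $B_1$, and (b) follows.

Assume now that $\rho<\bar r$ and $h(0)=0$, so $h\equiv0$. From $e=o(\ell)$ and \eqref{rho} we get $\int_{B_{3\rho}\setminus B_{\rho/4}}u^p=o(\ve^m)$. Since $u\leq C\ve^{-m}$ on this annulus, the integral of $u^{p+1}$ over it tends to zero. Small energy regularity bounds $\rho^mu$ on $B_{2\rho}\setminus B_{\rho/3}$. The Harnack inequality then applies to $v_i$, so $v_i$ converges uniformly on $\{\frac12\leq|y|\leq1\}$, necessarily to $|y|^{-2m}$. But the maximality of $\rho$ gives $\max_{|y|=1}v_i\to3$.
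\end{proof}

If $n\geq5$ and $\rho\geq c$, we agree that the symbol $h(0)$ stands for $0$.

\section{Sign restriction}

\begin{prop}\label{balance}
Every peak satisfies
\begin{gather}
|\nabla K_i(x_i)|\leq C(\ve+I/\rho),\label{trans}\\
\beta_2h(0)I+\beta_1\Delta K_i(x_i)\ve^2=o(I+\ve^2).\label{dil}
\end{gather}
\end{prop}

\begin{proof}
Apply \eqref{P2} on $B_{\rho/2}$. The boundary term is $O(I/\rho)$, and the interior term on the right is $O(\int r|\nabla u|^2+ru^2)=O(\ve)$. The left side is $(\beta_0+o(1))\partial_aK_i(x_i)+O(\ve)$. This proves \eqref{trans}.

Next apply \eqref{P1} on $B_{\si\rho}$, with $\si\in(0,\frac12)$ fixed. Since $U$ is radial, dominated convergence gives $\int_{B_{\si\rho}}xu^{p+1}=o(\ve)$. By Taylor's formula and \eqref{trans}, the left side of \eqref{P1} equals
\[
\beta_1\Delta K_i(x_i)\ve^2+o(\ve^2+I).
\]
If $n=4$ or $\rho\to0$, inserting $v=|y|^{-2m}+h$ into the boundary term gives
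\[
P(\si\rho)=I\big(-\beta_2h(0)+O(\si)+o(1)\big).
\]
In the remaining case $P(\si\rho)=O(I)=o(\ve^2)$.

In normal coordinates $g^{ab}x_b=x_a$, so $(x\cdot\nabla g^{ab})x_b=0$. Together with \eqref{cnc}, this bounds the interior term on the right of \eqref{P1} by
\[
C\int_{B_{\si\rho}}r^2|\nabla^Tu|^2+C\int_{B_{\si\rho}}r^2U_\ve^2.
\]
If $n\geq5$, the second integral is $O(\ve^{5/2})$. The first is $o(\ve^2)$ by dominated convergence, because $\nabla^TU=0$ and $U\in L^2$.

If $n=4$, the second integral is $O(\si^2\ve^2)$. For fixed $N$, the part of the first integral over $B_{N\ve}$ is $o(\ve^2)$. On $\Omega=B_{\si\rho}\setminus B_{N\ve}$ we multiply the equation by $r^2u$ and use
\[
r^2u_r^2+2ruu_r=(ru_r+2u)^2-\operatorname{div}_g(u^2x)+O(r^6)u^2
\]
to obtain
\[
\int_\Omega r^2|\nabla^Tu|^2dV\leq C\int_\Omega r^2(u^{4}+u^2)+\Big[\int_{\partial B_r}(r^2uu_r+ru^2)\Big]_{r=N\ve}^{r=\si\rho}.
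\]
The two boundary integrals equal $\ve^2(-|S^3|+O(N^{-2})+o(1))$ and $\ve^2(-|S^3|+O(\si)+o(1))$, so their leading terms cancel. The right side is therefore at most $C\ve^2(N^{-2}+\si+o(1))$.

Letting $i\to\infty$, and then $N\to\infty$ and $\si\to0$, gives \eqref{dil}.
\end{proof}

Let $D_i(x)=\dist_g(x,\Crit K_i)$. Since $K$ is a Morse function, $|\nabla K_i|\geq cD_i$.

\begin{coro}\label{alt}
For every peak, either $\rho=\bar r\to0$, or $I\leq C\ve^2$ and $D_i(x_i)\leq C\ve$.
\end{coro}

\begin{proof}
If $\rho\geq c$, then $I\leq C\ve^{2m}\leq C\ve^2$. If $\rho\to0$ and $\rho<\bar r$, the same bound follows from lemma \ref{limit}(c) and \eqref{dil}. Now use \eqref{trans}.
\end{proof}

\section{Blow-up set}\label{set}

\begin{lemma}\label{off}
Let $y_i\in M$ and $D=D_i(y_i)$. Suppose that $D^mu(y_i)\to\infty$ and $u\leq Cu(y_i)$ on $B_{D/2}(y_i)$. Then
\[
D^{m+1}u(y_i)\leq C\qquad\text{and}\qquad\int_{B_{D/2}(y_i)}u^p\geq cD^{m+1}.
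\]
\end{lemma}

\begin{proof}
Rescaled at $y_i$, the solutions converge to a bubble. Hence there is a peak of radius $\bar r=cD$ with $u(x_i)\approx u(y_i)$ and $\dist(x_i,y_i)=O(\ve)=o(D)$. The second alternative of corollary \ref{alt} is excluded, so $\rho=cD$. Then \eqref{trans} gives $D\leq C\ve^{2m}D^{-2m-1}$, that is, $D^{m+1}\leq C\ve^m$. Both claims follow, since $\int_{B_\ve(x_i)}u^p\approx\ve^m$.
\end{proof}

If $\max D_i^{m+1}u_i$ were unbounded, its maximum points would contradict lemma \ref{off}. So $u_i$ is locally bounded on $M\setminus\Crit K$. Maximizing $u_i$ near each critical point, we find a set $S\subset\Crit K$ such that $u_i$ is locally bounded on $M\setminus S$, and each $q\in S$ is the limit of a peak of fixed radius.

\begin{prop}\label{structure}
Consider the peak at $q\in S$. If $n=4$, then $\rho\geq c$. If $n=5$ or $6$, then $\rho\to0$, $\ell\approx\ve^{2-m}$, $h(0)>0$, and for some $\si>0$
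\[
u\leq C\ell\quad\text{on }B_\si\setminus B_\rho.
\]
\end{prop}

\begin{proof}
Corollary \ref{alt} gives $I\leq C\ve^2$ and $D_i(x_i)\leq C\ve$. For $n=4$ the first inequality says that $\rho\geq c$.

Let $n=5$ or $6$. Since $\Delta K(q)\neq0$, \eqref{dil} gives $I\approx\ve^2$. Hence $\rho\to0$ and $\ell\approx\ve^{2-m}\leq1$, and $h(0)>0$ by lemma \ref{limit}. The same lemma and \eqref{rho} yield
\begin{equation}\label{pot}
\int_{B_\si\setminus B_{\rho/3}}r^{-2m}u^p\leq C\ell\leq C,
\end{equation}
where $\si$ is so small that $B_{2\si}$ contains no other critical point of $K$.

We claim that $r^mu\leq C$ on $B_\si$. Otherwise the maximum points $y_i$ of $r^mu$ on $\overline B_\si$ satisfy $\rho\leq r(y_i)\to0$, and $D=D_i(y_i)=(1+o(1))r(y_i)$. Lemma \ref{off} applies and shows that the integral in \eqref{pot} is at least $cD^{1-m}$. This tends to infinity because $m>1$, and the claim is proved.

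The claim gives a uniform Harnack inequality on each sphere $\partial B_r$, $r\leq\si/2$. Comparing the supersolution $u$ with a positive solution of $L\psi=0$ on $B_\si$, we conclude that for $\rho\leq r\leq\si/2$,
\[
\max_{\partial B_r}u\leq C\min_{\partial B_r}u\leq C\min_{\overline B_r}u\leq C\ell.\qedhere
\]
\end{proof}

\section{Compactness}\label{comp}

When $n=4$, the argument of lemma \ref{limit}(a) shows that the Green's function of $g_q$ with pole $q$ has the form $\gamma|x|^{-2}+A(q)+o(1)$. Put $c_4=\gamma\kappa\beta_1/\beta_2$ if $n=4$, and $c_6=\kappa^2\beta_1/\beta_2$ if $n=6$.

\begin{defi}
An admissible function $K$ is \emph{resonant} in either of the following cases.

1) $n=4$, and for some nonempty set $\{q_1,\dots,q_N\}\subset\Crit K$ the matrix with diagonal entries $A(q_j)+c_4\Delta_gK(q_j)/K(q_j)$ and off-diagonal entries $G(q_j,q_l)$ is singular.

2) $n=6$, and $K(q)^2u(q)+c_6\Delta_gK(q)=0$ for some $q\in\Crit K$ and $u\in\Phi_K$.

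No function is resonant when $n=5$.
\end{defi}

\begin{theorem}\label{apriori}
Let $4\leq n\leq6$ and let $K$ be admissible. There is a constant $C$ such that $\int_Mu^{p+1}\leq C$ for all $u\in\Phi_{K'}$ and all $K'$ in a $C^3$ neighborhood of $K$. If $K$ is not resonant, we may also require $u\geq C^{-1}$ and $\|u\|_{C^{2,\alpha}(M)}\leq C$.
\end{theorem}

\begin{proof}
Take $K_i\to K$ and $u_i\in\Phi_{K_i}$. The volume bound follows from \eqref{rho} and proposition \ref{structure}. For the rest it suffices to show that $S=\emptyset$. Indeed, \eqref{green} gives $\max u_i\geq c$, and the Harnack inequality and elliptic estimates then complete the proof. Suppose that $S=\{q_1,\dots,q_N\}$ is not empty, and label the points so that $q_1$ has the largest scale $\ve$.

Let $n=5$. By proposition \ref{structure} and the Harnack inequality on compact subsets of $M\setminus S$, we have $u\leq C\ve^{1/2}$ outside the $N$ balls $B_\rho$. The integral of $u^p$ over each of these balls is $O(\ve^{3/2})$. At $q_1$ we thus have $e\leq C(\ve^{p/2}+\ve^{3/2})=o(\ell)$, which contradicts $h(0)>0$.

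Let $n=6$. Now $u_i$ is bounded outside the balls $B_\rho$, so it converges on $M\setminus S$ to a bounded nonnegative solution $u_\infty$, which extends across $S$. By dominated convergence and \eqref{green}, at $q_1$ we have $e\to K(q_1)u_\infty(q_1)/\kappa$; the factor comes from the normalization $K_i(x_i)=\kappa$. Since $h(0)>0$ and $\ell\approx1$, this limit is positive, so $u_\infty\in\Phi_K$. As $h(0)I=(e+o(1))\ve^2$, relation \eqref{dil} becomes
\[
\beta_2\frac{K(q_1)}{\kappa}u_\infty(q_1)+\beta_1\kappa\frac{\Delta_gK(q_1)}{K(q_1)}=0.
\]
Hence $K$ is resonant.

Let $n=4$. By \eqref{green}, \eqref{rho} and the Harnack inequality, on compact subsets of $M\setminus S$ the function $u_i$ is comparable to each of the $N$ scales. Then \eqref{green} gives $u_i/\ve\to\sum_l\alpha_lG(\cdot,q_l)$ with all $\alpha_l>0$. At $q_j$ this means that
\[
\frac{h(0)I}{\ve^2}\to\frac1{\gamma\alpha_j}\Big(A(q_j)\alpha_j+\sum_{l\neq j}G(q_j,q_l)\alpha_l\Big).
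\]
By \eqref{dil}, the vector $(\alpha_l)$ lies in the kernel of the matrix in case 1), and again $K$ is resonant.
\end{proof}

\noindent\emph{Proof of theorem \ref{main1}.} Fix an integer $s>\frac n2+4$. The map $\mathcal K(u)=-u^{-p}L_gu$, from positive functions in $H^{s+2}(M)$ to $H^s(M)$, is smooth and Fredholm of index zero. Its regular points are the nondegenerate solutions. Recall the Sard--Smale theorem \cite{Sm}: the regular values of a $C^1$ Fredholm map of index at most zero between separable Banach manifolds form a residual set.

Admissible functions are open and dense among positive functions in $H^s$. We check that the non-resonant ones are dense. If $n=4$, adding $\tau_j|x|^2$, suitably cut off, near each critical point $q_j$ changes only the diagonals of the matrices. Each determinant is then a nonzero polynomial in the $\tau_j$.

If $n=6$, near a fixed admissible function the critical points $q_j(K)$ are $C^1$ functions of $K$. Set
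\[
F_j(u)=(K^2u+c_6\Delta_gK)(q_j(K)),\qquad K=\mathcal K(u).
\]
Vary $u$ by a function equal to $|x|^4$ near $q_j$. This leaves $q_j$, $u(q_j)$ and $K(q_j)$ unchanged, and it changes $\Delta_gK(q_j)$ at a nonzero rate. So $\{F_j=0\}$ is a $C^1$ hypersurface, on which $\mathcal K$ has index $-1$. Its image contains no regular value of this restriction, and is therefore meager.

By theorem \ref{apriori}, a dense set of positive $K\in H^s$ have a $C^3$ neighborhood on which the solutions obey uniform bounds. For $n=3$ this holds at every admissible $K$, by \cite{CGY,Li1,SZ} on the sphere and \cite{LZ} otherwise. Within each such neighborhood the regular values of $\mathcal K$ are dense in $H^s$. The uniform bounds show that nondegeneracy of all solutions is a $C^3$-open condition there, and that it makes $\Phi_K$ finite. Smooth functions are dense in $H^s$ and $s$ is arbitrary, so the theorem follows. \qed

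\section{Approximate solutions and the correction term}

In this section and the next we assume the hypotheses of theorem \ref{towers}. In particular
\[
1<p<2<m.
\]
We may suppose that $K_0=\kappa$ near $q_0$. Put $\omega=1$ if $W_g(q_0)\neq0$. Otherwise put $\omega=0$ and, for $\xi$ near $q_0$, choose $g_\xi$ flat on a fixed ball. Fix a smooth orthonormal frame near $q_0$, and let $Q$ be the Hessian matrix of $H$ at $q_0$.

For small $\delta$ the function $K$ has a critical point $q$ within $O(\delta)$ of $q_0$. After multiplying $K$ by a constant of size $1+O(t)$, we have $K(q)=\kappa$. From now on $r=\dist_g(\cdot,q)$. Then $|K-K_0|\leq Ctr^2$ on $M$, and in normal coordinates near $q$
\begin{equation}\label{taylor}
K=\kappa+\tfrac t2Q(x,x)+O\big(t(\delta+t+r)r^2\big).
\end{equation}

Let $T>1$ be a constant to be chosen later, and define $\lambda>0$ by $\lambda^{m-2}+\omega\lambda^2=t$. The parameters of a tower of height $k$ are
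\[
(d_j,\zeta_j)_{j=1}^k\in\mathcal D=\big([T^{-1},T]\times\overline B_{1/2}\big)^k.
\]
They determine scales and centers by
\[
\ve_0=1,\quad\ve_1=d_1\lambda,\quad\ve_j=d_j(t\ve_{j-1}^m)^{\frac1{m-2}}\ \ (j\geq2),\quad\xi_j=\exp_q(\ve_j\zeta_j).
\]
\emph{Below, constants may depend on $T$, and $o(1)$ refers to $t\to0$. All estimates are uniform in $k$, $j$, $K$ and the parameters.}

Write $\mu_j=t\ve_j^2$, $\theta_{ij}=\min\{\ve_i/\ve_j,\ve_j/\ve_i\}$ and $\theta_j=\theta_{j-1,j}$. By induction, for $j\geq1$,
\begin{equation}\label{scales}
\ve_j/\ve_{j-1}\leq Tt^{\frac1{m-2}},\qquad\theta_j^m\leq C\mu_j,\qquad\omega\ve_j^2\leq Ct,
\end{equation}
and $\theta_j^m=d_j^{m-2}\mu_j$ when $j\geq2$. Sums over scales are therefore dominated by geometric series. In particular, since $\mu_{j+1}=o(\mu_j)$, for fixed $\nu>0$ we have
\begin{equation}\label{sums}
\sum_{0\leq i<j}\theta_{ij}^{m\nu}\leq C\mu_j^\nu,\qquad\sum_{i>j}\theta_{ij}^{m\nu}=o(\mu_j^\nu).
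\end{equation}

Fix a radial cutoff $0\leq\chi\leq1$, equal to $1$ near the origin, with support so small that $K_0=\kappa$ on it in all the charts used. Choose smooth functions $Y_0,\dots,Y_n$ supported in $\{1<|y|<2\}$ with $\int Y_aZ_b=\delta_{ab}$. In conformal normal coordinates $z$ at $\xi_j$, with $y=z/\ve_j$, set
\begin{gather*}
\Psi_j=\Lambda_{\xi_j}\chi(z)\ve_j^{-m}U(y),\qquad Z_{ja}=\Lambda_{\xi_j}\chi(z)\ve_j^{-m}Z_a(y),\\
Y_{ja}=\Lambda_{\xi_j}^p\ve_j^{-m-2}Y_a(y).
\end{gather*}
The approximate solution is $\Psi=\sum_{j=0}^k\Psi_j$, where $\Psi_0=u_0$.

Let $U_j=\ve_j^m(\ve_j^2+r^2)^{-m}$ and $V_j=r^mU_j$. Then $\Psi_j\leq CU_j$, $|Z_{ja}|\leq C\Psi_j$, and
\begin{equation}\label{V}
V_j\leq\min\Big\{\frac r{\ve_j},\frac{\ve_j}r\Big\}^m,\qquad V_iV_l\leq\theta_{il}^m\min\Big\{1,\frac r{\ve_l},\frac{\ve_i}r\Big\}^{2m}\quad(i<l).
\end{equation}
We use two norms on measurable functions, neither of which depends on the tower:
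\[
\|\varphi\|=\sup_Mr^{m-p}|\varphi|,\qquad\|f\|'=\sup_Mr^{m+2-p}|f|.
\]

\begin{lemma}\label{error}
The error $E=L_g\Psi+K\Psi^p$ satisfies $\|E\|'\leq Ct^{p/2}$.
\end{lemma}

\begin{proof}
Write $E=\sum_{j\geq0}E_j+K(\Psi^p-\sum_j\Psi_j^p)$, where $E_j=L_g\Psi_j+K\Psi_j^p$. Since $U$ is radial, \eqref{cnc} gives
\begin{equation}\label{radial}
L_{g_\xi}U_\ve+\kappa U_\ve^p=\big(-c(n)R_{g_\xi}+\omega\,O(|z|^4)\big)U_\ve=\omega\,O(|z|^2)U_\ve.
\end{equation}
The cutoff contributes $O(\ve_j^m)$. Using \eqref{scales} we obtain $|E_0|\leq Ctr^2$ and
\begin{equation}\label{Ej}
|E_j|\leq Ct\ve_j^{-m}(1+r/\ve_j)^{2-2m}+C\ve_j^m,\qquad j\geq1.
\end{equation}
After multiplication by $r^{m+2}$ the first term is at most $Ctr^2\min\{r/\ve_j,\ve_j/r\}^{m-2}$. Also $\sum_{j\geq1}\ve_j^m\leq Ct$. Hence $r^{m+2}\sum_j|E_j|\leq Ctr^2$.

Squaring a sum and using the subadditivity of $s\mapsto s^{p/2}$, we have for $s_i\geq0$
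\begin{equation}\label{sub}
0\leq\Big(\sum s_i\Big)^p-\sum s_i^p\leq2\sum_{i<l}(s_is_l)^{p/2}.
\end{equation}
By \eqref{sums} and \eqref{V} it follows that
\[
r^{m+2}\Big(\Psi^p-\sum_j\Psi_j^p\Big)\leq Ct^{p/2}\sum_{l\geq1}\ve_l^p\min\{1,r/\ve_l\}^{mp}\leq Ct^{p/2}r^p.\qedhere
\]
\end{proof}

Let $\cL=L_g+pK\Psi^{p-1}$. Equations are understood in the sense of distributions on $M$.

\begin{lemma}\label{linear}
If $t$ is small and $\|f\|'<\infty$, the problem
\[
\cL\varphi=f+\sum_{j,a}c_{ja}Y_{ja},\qquad\int_M\varphi Y_{ja}=0\quad(1\leq j\leq k,\ 0\leq a\leq n),
\]
has a unique solution $(\varphi,c)$ with $\|\varphi\|<\infty$. It satisfies
\[
\|\varphi\|+\max_{j,a}\ve_j^{-p}|c_{ja}|\leq C\|f\|'.
\]
\end{lemma}

\begin{proof}
If the estimate fails, there is a sequence of solutions, with $t\to0$ and arbitrary heights $k$, for which the left side equals $1$ and $\|f\|'\to0$. Either $r^{m-p}|\varphi|\geq\frac13$ at some point, and we let $s$ be the value of $r$ there, or $\ve_j^{-p}|c_{ja}|\geq\frac13$ for some $j,a$, and we let $s=\ve_j$. Along a subsequence $q$ converges and one of the following occurs. In each case elliptic estimates give locally uniform convergence away from the puncture.

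\emph{Case 1: $s\geq c$.} Away from the limit of $q$ we have $\Psi\to u_0$, and the supports of the $Y_{ja}$ shrink to that point. So $\varphi$ converges to a nonzero solution of $(L_g+pK_0u_0^{p-1})\varphi=0$ on the punctured manifold, bounded by $r^{p-m}$. The singularity is removable since $m-p<n-2$. This contradicts the nondegeneracy of $u_0$.

\emph{Case 2: $s\to0$ and $\min_j|\log(s/\ve_j)|\to\infty$.} By \eqref{V}, $r^2\Psi^{p-1}\to0$ where $r\approx s$. Thus $s^{m-p}\varphi(\exp_q(sy))$ converges to a nonzero harmonic function on $\RR^n\setminus\{0\}$ bounded by $|y|^{p-m}$. There is no such function, since $0<m-p<n-2$.

\emph{Case 3: $s\approx\ve_j$ for some $j\geq1$, which may vary along the sequence.} We may assume that $\zeta_j\to\zeta$ and $\ve_j^{-p}c_{ja}\to\hat c_a$. Then $\ve_j^{m-p}\varphi(\exp_q(\ve_jy))$ converges to a function $\hat\varphi$ with $|\hat\varphi|\leq|y|^{p-m}$ and
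\[
\Delta\hat\varphi+p\kappa U(y-\zeta)^{p-1}\hat\varphi=\sum_a\hat c_aY_a(y-\zeta),\qquad\int\hat\varphi\,Y_a(y-\zeta)\,dy=0.
\]
The singularity at $0$ is again removable. Testing with $Z_b(y-\zeta)$ gives $\hat c_b=0$, because the boundary terms on $\partial B_N$ are $O(N^{p-m})$. So $\hat\varphi$ is a combination of the $Z_b(y-\zeta)$, and the orthogonality conditions force $\hat\varphi=0$. This contradicts the choice of $s$.

For existence, fix the tower. The operator $(\Delta_g-1)^{-1}$ is bounded from $\|\cdot\|'$ to $\|\cdot\|$, because $2<m+2-p<n$. It maps the unit ball of $\|\cdot\|$ to a family that is locally equicontinuous off $q$ and bounded by $Cr^{p'-m}$ for some $p'>p$. Such a family is precompact for $\|\cdot\|$. Consequently
\[
(\varphi,c)\mapsto\Big((\Delta_g-1)^{-1}\big(\cL\varphi-\textstyle\sum c_{ja}Y_{ja}\big),\ \int\varphi Y_{ja}\Big)
\]
is a compact perturbation of the identity. It is injective by the estimate, and hence bijective.
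\end{proof}

\begin{prop}\label{correction}
For small $t$ there is $\varphi$ with $\|\varphi\|\leq Ct^{p/2}$, depending continuously on the parameters in $\mathcal D$, such that $u=\Psi+\varphi$ solves
\begin{equation}\label{proj}
L_gu+Ku_+^p=\sum_{j,a}c_{ja}Y_{ja}
\end{equation}
for some constants $c_{ja}$.
\end{prop}

\begin{proof}
Let $\mathcal R(\varphi)=K\big((\Psi+\varphi)_+^p-\Psi^p-p\Psi^{p-1}\varphi\big)$. Since $1<p<2$,
\[
|\mathcal R(\varphi_1)-\mathcal R(\varphi_2)|\leq C(|\varphi_1|+|\varphi_2|)^{p-1}|\varphi_1-\varphi_2|.
\]
As $r^{m+2-p}r^{p(p-m)}=r^{p^2-p}$ is bounded, the same inequality holds with $\|\cdot\|'$ on the left and $\|\cdot\|$ on the right. Consider the map sending $\varphi$ to the solution in lemma \ref{linear} with $f=-E-\mathcal R(\varphi)$. By lemma \ref{error} it is a uniform contraction of a ball of radius $Ct^{p/2}$. It depends continuously on the parameters, and so does its fixed point.
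\end{proof}

\section{Blow-up of solutions for $n\geq7$}

It remains to choose the parameters so that the $c_{ja}$ vanish. With $u$ as in proposition \ref{correction}, define
\[
P_{ja}=\int_M(L_gu+Ku_+^p)Z_{ja}\,dV_g.
\]
The next proposition is the counterpart of proposition \ref{balance}. Put $\beta_3=\frac{c(n)}{6n}\int|y|^2U^2$, which is finite for $n\geq7$. Let $s_1=u_0(q)$, and $s_j=U(\zeta_{j-1})$ for $j\geq2$.

\begin{prop}\label{reduced}
For $1\leq j\leq k$ and $1\leq a\leq n$,
\begin{align*}
P_{j0}&=\beta_1(\tr Q)\mu_j+\beta_2s_j\theta_j^m+\beta_3|W_g(\xi_j)|^2\ve_j^4+(O(\delta)+o(1))\mu_j,\\
P_{ja}&=\beta_0(Q\zeta_j)_a\,\mu_j+(O(\delta)+o(1))\mu_j.
\end{align*}
\end{prop}

\begin{proof}
Fix $j$ and $0\leq a\leq n$, and write $Z=Z_{ja}$ and $\Psi'=\Psi-\Psi_j$. Then
\[
P_{ja}=\int\mathcal R(\varphi)Z+\int\varphi\,\cL Z+\sum_i\int E_iZ+\int K\Big(\Psi^p-\sum_i\Psi_i^p\Big)Z.
\]
Error terms are estimated in polar coordinates at $q$, where $dV_g$ is bounded by $Cr^{2m+2}\frac{dr}r$. We also use $\ve_j^m\leq\theta_j^m\leq C\mu_j$.

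\emph{Step 1: the nonlinear term.} Since $p<2$, we have $|\mathcal R(\varphi)|\leq C\Psi^{p-2}\varphi^2$ and $\Psi^{p-2}|Z|\leq C\Psi_j^{p-1}\leq C\ve_j^2r^{-4}$. Therefore
\[
\int|\mathcal R(\varphi)Z|\leq Ct^p\ve_j^2\int_0^Cr^{2p-3}dr=o(\mu_j).
\]

\emph{Step 2: the linear term.} The difference $\Psi^{p-1}-\Psi_j^{p-1}$ is bounded both by $(\Psi')^{p-1}$ and by $\Psi_j^{p-2}\Psi'$, hence by their geometric mean. Using the equation for $Z_a$, we get
\[
|\cL Z|\leq C\Big(\omega U_j+\ve_j^m+tr^2U_j^p+\sum_{i\neq j}(U_iU_j)^{p/2}\Big).
\]
We integrate each term against $|\varphi|\leq Ct^{p/2}r^{p-m}$. Since $m>2$, we can fix $\tau$ with $4-p<\tau<\min\{m,p+2\}$. Then $V_j\leq(\ve_j/r)^\tau$, and by \eqref{scales} the first term contributes at most
\[
C\omega t^{p/2}\ve_j^\tau\leq Ct^{(p+\tau-4)/2}\mu_j=o(\mu_j).
\]
The second and third contribute $O(t^{p/2}\ve_j^m)$ and $O(t^{1+p/2}\ve_j^{2+p})$, which are $o(\mu_j)$. For the sum, \eqref{V} gives
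\[
t^{p/2}\int(V_iV_j)^{p/2}r^p\frac{dr}r\leq C\theta_{ij}^{mp/2}\max\{\mu_i,\mu_j\}^{p/2}.
\]
By \eqref{sums} the terms with $i>j$ add up to $O(\mu_j^p)$. For $i<j$ we have $\mu_i=\theta_{ij}^{-2}\mu_j$, so these terms add up to at most
\[
C\mu_j^{p/2}\sum_{i<j}\theta_{ij}^{(m-2)p/2}\leq C\mu_j^{p(m-1)/m}.
\]
This is $o(\mu_j)$ because $\frac{p(m-1)}m=1+\frac{m-2}{m^2}>1$.

\emph{Step 3: the errors $E_i$ with $i\neq j$.} The terms $C\ve_i^m$ in \eqref{Ej}, together with $E_0$, contribute $O(t\ve_j^m)=o(\mu_j)$. Since $2m>4$, the other term in \eqref{Ej} satisfies
\[
t\ve_i^{-m}\int(1+r/\ve_i)^{2-2m}U_j\,dV\leq
\begin{cases}C\theta_{ij}^m\mu_i,&i<j,\\ C\theta_{ij}^{m-2}\mu_j,&i>j.\end{cases}
\]
Here we used $U_j\leq\ve_j^mr^{-2m}$ in the first case and $1+r/\ve_i\geq r/\ve_i$ in the second. The sum over $i$ is $o(\mu_j)$.

\emph{Step 4: the error $E_j$.} We compute in the metric $g_{\xi_j}$. Let $R^{(2)}$ be the quadratic Taylor polynomial of its scalar curvature. By \eqref{radial}, and since $\int|y|^{5/2}U^2<\infty$,
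\[
\int(L_g\Psi_j+\kappa\Psi_j^p)Z=-c(n)\ve_j^4\int_{\RR^n}R^{(2)}UZ_a+O(\omega\ve_j^{9/2}+\ve_j^{2m}).
\]
The remainder is $o(\mu_j)$. The integral vanishes by parity if $a\geq1$. If $a=0$ it equals $2\int R^{(2)}U^2=\frac1n\Delta R(0)\int|y|^2U^2$, which by \eqref{cnc} produces the term $\beta_3|W_g(\xi_j)|^2\ve_j^4$.

Next, \eqref{taylor} and $\int(1+|y|)^3U^{p+1}<\infty$ give
\[
\int(K-\kappa)\Psi_j^pZ=\frac{\mu_j}2\int_{\RR^n}Q(\zeta_j+y,\zeta_j+y)U^pZ_a+(O(\delta)+o(1))\mu_j.
\]
Now $(p+1)U^pZ_0=-\operatorname{div}(yU^{p+1})$, and $(p+1)U^pZ_a=-\partial_aU^{p+1}$ for $a\geq1$. Integration by parts yields the terms $\beta_1(\tr Q)\mu_j$ and $\beta_0(Q\zeta_j)_a\mu_j$.

\emph{Step 5: the interaction.} Considering $B\leq A$ and $B\geq A$ separately, one sees that for $A,B\geq0$
\[
A\,\big|(A+B)^p-A^p-B^p-pA^{p-1}B\big|\leq C(AB)^{\frac{p+1}2}.
\]
Apply this to $\Psi_j$ and $\Psi'$, and apply \eqref{sub} to $\Psi'$. It follows that the last integral in $P_{ja}$ differs from $p\int K\Psi_j^{p-1}\Psi'Z$ by at most
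\begin{equation}\label{inter}
C\int(\Psi_j\Psi')^{\frac{p+1}2}+C\sum_{i<l,\ i,l\neq j}\int(V_iV_l)^{p/2}V_j\frac{dr}r.
\end{equation}
Fix $\nu$ with $\frac2{p+1}<\nu<1$. By \eqref{V}, the $L^{\frac{p+1}2}$ norm of $U_iU_j$ is at most $C\theta_{ij}^m|\log\theta_{ij}|\leq C\theta_{ij}^{m\nu}$. Minkowski's inequality and \eqref{sums} show that the first term of \eqref{inter} is $O(\mu_j^{\nu(p+1)/2})=o(\mu_j)$. Again by \eqref{V},
\[
\int(V_iV_l)^{p/2}V_j\frac{dr}r\leq
\begin{cases}
C\theta_{il}^{mp/2}\theta_{lj}^m,&i<l<j,\\
C(\theta_{ij}\theta_{jl})^{mp/2},&i<j<l,\\
C\theta_{il}^{mp/2}\theta_{ij}^m,&j<i<l.
\end{cases}
\]
By \eqref{sums} each of the three sums is $o(\mu_j)$.

Finally consider $p\int K\Psi_j^{p-1}\Psi'Z$. The bubbles with $i>j$ contribute at most $C\sum_{i>j}\theta_{ij}^m=o(\mu_j)$. The function $\ve_{j-1}^m\sum_{i<j}\Psi_i$ is bounded on $M$, and equals $s_j+o(1)$ on $\{r\leq N\ve_j\}$ for each fixed $N$. Since $U^p$ is integrable, the terms with $i<j$ contribute
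\[
\theta_j^m\Big(s_j\,p\kappa\int_{\RR^n}U^{p-1}Z_a+o(1)\Big).
\]
Here $p\kappa\int U^{p-1}Z_a$ equals $\beta_2$ for $a=0$ and vanishes otherwise.
\end{proof}

\noindent\emph{Proof of theorem \ref{towers}.} Put $\eta=\lambda^{m-2}/t\in(0,1]$, so that $1-\eta=\omega\lambda^2/t$. For $j\geq2$ we have $\omega\ve_j^2=o(t)$. Up to an error $O(\delta)+o(1)$, proposition \ref{reduced} therefore gives
\begin{align*}
P_{10}/\mu_1&=\beta_1\tr Q+\eta\beta_2s_1d_1^{m-2}+(1-\eta)\beta_3|W_g(\xi_1)|^2d_1^2,\\
P_{j0}/\mu_j&=\beta_1\tr Q+\beta_2s_jd_j^{m-2},\qquad j\geq2.
\end{align*}
The numbers $s_j$ lie between fixed positive constants, and so does $|W_g(\xi_1)|$ when $\eta<1$. Moreover $\tr Q<0$ and $Q$ is invertible. We can thus choose first $T$ large, then $\delta$ small, and then $t_0$ small, all independently of $k$, so that for every $j$
\begin{gather*}
P_{j0}<0\ \text{ if }d_j=T^{-1},\qquad P_{j0}>0\ \text{ if }d_j=T,\\
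\sum_{a=1}^nP_{ja}(Q\zeta_j)_a>0\ \text{ if }|\zeta_j|=\tfrac12.
\end{gather*}
The linear homotopy from $(P_{ja})$ to $(d_j-1,Q\zeta_j)_{j=1}^k$ has no zero on $\partial\mathcal D$, and the latter map has degree $\pm1$. Hence all the $P_{ja}$ vanish at some point of $\mathcal D$.

By \eqref{proj}, $P_{ja}=\sum_{i,b}c_{ib}\int Y_{ib}Z_{ja}$. The integrals equal $\delta_{ab}+o(1)$ if $i=j$ and are $O(\theta_{ij}^m)$ otherwise. The matrix is diagonally dominant, so all the $c_{ib}$ vanish. Thus $L_gu+Ku_+^p=0$.

For fixed $k$ we have $u=O(r^{p-m})$. By \eqref{green}, a bound $u=O(r^{\nu-m})$ with $\nu>0$ improves to $O(r^{\nu'-m})$ for every $\nu'<\min\{p\nu,m\}$, and to $O(1)$ if $p\nu>m$. So $u$ is bounded. On each of the disjoint annuli $\{\ve_j\leq r\leq2\ve_j\}$ we have $r^mu\geq c-Ct^{p/2}\geq c/2$. It follows from \eqref{green} that $u$ is positive, and hence smooth, and each annulus contributes a fixed amount to $\int u^{p+1}$. \qed

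\medskip

\noindent\emph{Proof of theorem \ref{main2}.} Let $\mathcal N$ be the $C^2$ interior of the set of $K\in C^\infty_+(M)$ satisfying (a). The points $q_0$ at which $W_g(q_0)\neq0$, or near which $W_g\equiv0$, are dense in $M$. Taking $H=-|x|^2$ near such a point, theorem \ref{towers} shows the following: if $K_0$ is constant on some open set and has a nondegenerate solution, then $K_0$ lies in the $C^\infty$ closure of $\mathcal N$.

A positive constant has a solution, by the resolution of the Yamabe problem \cite{LP}. By lemma \ref{nondeg} it is a $C^\infty$ limit of such functions $K_0$. This proves (b), and shows that $\mathcal N\neq\emptyset$.

In (c), lemma \ref{nondeg} allows us to assume that $K$ has a nondegenerate solution. In normal coordinates at a maximum point of $K$, put $K_0=K+\chi(x/s)(\max K-K)$. Then $K_0$ is constant near that point and $\|K_0-K\|_{C^{1,\alpha}}=O(s^{1-\alpha})$. By the implicit function theorem $K_0$ has a nondegenerate solution when $s$ is small. \qed

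\appendix
\section{Auxiliary results}

\begin{prop}[Pohozaev identities]
Let $u$ solve \eqref{eq} on a normal coordinate ball $\overline B_s$. Put $\mathfrak a^{bc}=Jg^{bc}$ and $\mathfrak b=c(n)JR$. Then
\begin{multline}\label{P1}
\frac1{p+1}\int_{B_s}x\cdot\nabla(JK)\,u^{p+1}dx\\
=P(s)+\int_{B_s}\Big(\frac12(x\cdot\nabla\mathfrak a^{bc})u_bu_c+\big(\mathfrak b+\tfrac12x\cdot\nabla\mathfrak b\big)u^2\Big)dx,
\end{multline}
where
\[
P(s)=\int_{\partial B_s}J\Big(su_r^2+muu_r-\frac s2|\nabla u|_g^2-\frac s2c(n)Ru^2+\frac s{p+1}Ku^{p+1}\Big).
\]
Moreover, for $1\leq a\leq n$,
\begin{multline}\label{P2}
\frac1{p+1}\int_{B_s}\partial_a(JK)\,u^{p+1}dx=\frac12\int_{B_s}\big(\partial_a\mathfrak a^{bc}\,u_bu_c+\partial_a\mathfrak b\,u^2\big)dx\\
+O\Big(\int_{\partial B_s}|\nabla u|^2+u^2+u^{p+1}\Big).
\end{multline}
\end{prop}

\begin{proof}
Multiply $\partial_b(\mathfrak a^{bc}u_c)-\mathfrak bu+JKu^p=0$ by $x\cdot\nabla u+mu$, respectively by $\partial_au$, and integrate by parts.
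\end{proof}

\begin{lemma}\label{nondeg}
Let $u_*\in\Phi_{K_*}$ with $K_*\in C^\infty_+(M)$, and let $B$ be a sufficiently small closed ball. Every $C^\infty$ neighborhood of $u_*$ contains a function $u$, equal to $u_*$ on $B$, which is a nondegenerate solution for $K=-u^{-p}L_gu$.
\end{lemma}

\begin{proof}
Take the ball and an open neighborhood of $u_*$ so small that $K>0$ and $-L_g-pKu^{p-1}$ is positive on $H^1_0(B)$. Among the functions in this neighborhood that equal $u_*$ on $B$, choose $u$ for which the kernel of the linearization has least dimension. After a conformal change $u\equiv1$, and the linearization is $\Delta+(p-1)K$. Let $\phi$ belong to its kernel.

Let $\psi$ be smooth and supported in $M\setminus B$. Replacing $u$ by $1+s\psi$, and $K$ accordingly, adds $-ps\Delta\psi/(1+s\psi)$ to the linearization. By minimality and upper semicontinuity the dimension of the kernel is constant for small $s$, so there are kernel elements $\phi_s\to\phi$. Self-adjointness gives $\int\phi\phi_s\Delta\psi/(1+s\psi)=0$, and hence $\int\phi^2\Delta\psi=0$.

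Thus $\phi^2$ is harmonic on the connected set $M\setminus B$, where it must vanish identically or nowhere. We may therefore assume that $\phi\geq0$ outside $B$. Positivity of the operator on $H^1_0(B)$ then gives $\phi\geq0$ on $M$. Since $\int K\phi=0$, we conclude that $\phi=0$.
\end{proof}

\end{document}
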